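\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\baselineskip=15.5pt

\title[Unirationality and torus actions]{On the unirationality of Fano
manifolds of Picard number one with a torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of Picard number one on which
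$\Gm$ acts nontrivially. We prove that $X$ is unirational. More precisely, the
automorphism group of the affine cone over $X$ is infinitely transitive on an
open subset whose complement has codimension at least two, and $X$ is dominated
by a morphism from an affine space. In particular, every K\"ahler--Einstein Fano
manifold of Picard number one with infinitely many automorphisms is unirational.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. If a linear algebraic group acts
on $X$ with a dense orbit, then $X$ is unirational. This applies to spherical
varieties, and also to non-spherical ones such as the compactification of
${\rm PSL}(n,\CC)/T$ whose connected automorphism group was computed by Biswas,
Kannan and Nagaraj \cite{BKN}. We ask how much symmetry is needed for this
conclusion.

The question is of most interest for Fano manifolds. These are rationally
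connected \cite{Ca}, \cite{KMM}, and it is a classical problem to decide which
of them are unirational. The Fano threefolds with infinite automorphism group
have been classified, and those of Picard number one turn out to be rational
\cite{KPS}, \cite{CPS}. In arbitrary dimension, a theorem of
Bia{\l}ynicki-Birula \cite{BB} shows that a torus action with finitely many
fixed points forces rationality. For a general action of $\Gm$, it shows that
$X$ is birational to $F\times\PP^c$, where $F$ is a component of the fixed
locus. The action on $F$ is trivial, so this step cannot be repeated.

Our first main result (Theorem \ref{thm1}) is that, in Picard number one, a
one-dimensional torus is enough:
\begin{quote}
\emph{A smooth projective variety of Picard number one with a nontrivial action
of $\Gm$ is unirational.}
\end{quote}
Nothing is assumed about the dimension, the index, the weights or the fixed
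locus. The theorem follows from a criterion which is valid for every Picard
number (Proposition \ref{prop1}). It covers all K\"ahler--Einstein Fano
manifolds of Picard number one with infinite automorphism group. We also deduce
that a Fano manifold of Picard number one is unirational if it has a smooth
$\Gm$--equivariant degeneration to a non-isomorphic variety, and that it is
rational if it carries an effective action of a torus of rank $r\geq 1$ with
$\dim X\leq 2r+2$.

Our second main result (Theorem \ref{thm2}) shows that such an $X$ is close to
a compactification of a homogeneous space, even when $\Aut(X)$ has dimension
one. Let $Y$ be the affine cone over $X$ for the ample generator of $\Pic(X)$.
Then
\begin{itemize}
\item the group generated by the $\Ga$--subgroups of $\Aut(Y)$ has an open
orbit, whose complement has codimension at least two,
\item this group is $m$--transitive on the open orbit for every $m$, and
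\item there is a morphism $\Af^N\longrightarrow X$ whose image contains the
complement of a closed subset of codimension at least two.
\end{itemize}
Infinite transitivity, on the whole smooth locus, was known for cones over
particular Fano manifolds, for instance flag varieties \cite{AKZ} and
Fano--Mukai fourfolds of genus ten \cite{PZ}.

The proofs are short. The flow gives an affine fibration at each of its two
ends, and the main point is that in Picard number one the two fibrations have no
common quotient. The two extremal fixed components, and the birational map
between the corresponding extremal quotients, are studied in \cite{BWW} and
\cite{ORSW}. The idea of obtaining transitivity from several rational
fibrations is used by Bogomolov, Karzhemanov and Kuyumzhiyan \cite{BKK}. The
passage from cylinders in $X$ to $\Ga$--actions on $Y$ is due to Kishimoto,
Prokhorov and Zaidenberg \cite{KPZ}, and the passage from an open orbit to
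infinite transitivity is a theorem of \cite{AFKKZ}. We do not settle the case
where the identity component of $\Aut(X)$ is unipotent, and we do not prove
rationality in general.

\section{Preliminaries and notation}\label{se2}

All varieties are irreducible and defined over $\CC$. The function field of $X$
is denoted by $\CC(X)$.

Let $\Gm$ act on a smooth quasi-projective variety $X$, and let $F$ be a
connected component of the fixed locus. It is smooth. Suppose that all weights
of $\Gm$ on the normal bundle of $F$ are positive. By \cite[Section 4]{BB}, the
set
$$
X^+\,=\,\{x\in X \,\mid\, \lim_{t\to 0}t\cdot x\in F\}
$$
is open in $X$, the limit defines a morphism $\pi_+:X^+\longrightarrow F$, and
$F$ is covered by open subsets $F^\circ$ with equivariant isomorphisms
\begin{equation}\label{bb}
\pi_+^{-1}(F^\circ)\,\simeq\, F^\circ\times V
\end{equation}
over $F^\circ$. Here $V$ is a representation of $\Gm$ with positive weights.

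If $X$ is projective, there is exactly one such component. It is called the
\emph{source}, and is denoted by $F_+$. The source of the inverse action is
called the \emph{sink}. We denote it by $F_-$, and the corresponding fibration
by $\pi_-:X^-\longrightarrow F_-$.

Suppose now that $X$ is projective of Picard number one and that the action is
nontrivial. Then $X$ is uniruled, so $K_X$ is not nef, and hence $X$ is Fano.
In particular, $\Pic(X)\simeq\ZZ$. The restriction
$\Pic(X)\longrightarrow\Pic(X^+)$ is surjective, and $\pi_+^*$ is injective
because $\pi_+$ has a section. Hence $F_+$ is either a point or a variety of
Picard number one (compare \cite{BWW}). By \cite{MS}, a smooth projective
variety with a nonzero vector field vanishing on an ample prime divisor is a
projective space. So if $F_+$ is a divisor, then $X$ is a projective space.

Next let $Y$ be an affine variety. Actions of $\Ga$ on $Y$ correspond, by
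exponentiation, to locally nilpotent derivations of $\CC[Y]$. Let $\SAut(Y)$ be
the group generated by all $\Ga$--subgroups of $\Aut(Y)$. It is a normal
subgroup of $\Aut(Y)$. If $\Gamma\subset\Aut(Y)$ is generated by a family of
$\Ga$--subgroups, then the following hold \cite[Sections 1 and 2]{AFKKZ}.
\begin{enumerate}
\item[(a)] For $y\in Y$ there are members $H_1,\ldots,H_N$ of the family with
$\Gamma\cdot y=H_1\cdots H_N\cdot y$. Thus every orbit is the image of a
morphism from an affine space.
\item[(b)] If $\CC(Y)^\Gamma=\CC$, then $\Gamma$ has an open orbit.
\item[(c)] If $\dim Y\geq2$ and $\SAut(Y)$ has an open orbit, then $\SAut(Y)$
is $m$--transitive on this orbit for every $m\geq1$.
\end{enumerate}

\section{The two ends of a torus action}

We begin with a lemma on function fields.

\begin{lemma}\label{lem1}
Let $X$ be a variety, and let $K_+$ and $K_-$ be subfields of $K=\CC(X)$
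containing $\CC$. Assume that $K$ is purely transcendental over each of them,
and that $K_+\cap K_-=\CC$. Then $X$ is unirational.
\end{lemma}

\begin{proof}
We may assume that $X$ is affine. By hypothesis it has open subsets isomorphic
to $B_\pm\times\Af^{c_\pm}$, where $\CC(B_\pm)=K_\pm$. The vector group
$G_\pm=\CC^{c_\pm}$ acts on the corresponding open subset by translations, and
$K^{G_\pm}=K_\pm$. Let $\Gamma$ be the group of birational automorphisms of $X$
generated by $G_+$ and $G_-$. Then $K^\Gamma=\CC$.

We first show that the union of the graphs of the elements of $\Gamma$ is dense
in $X\times X$. Otherwise a nonzero regular function on $X\times X$ vanishes on
all these graphs. So there are $b_1,\ldots,b_k\in\CC[X]$, linearly independent
over $\CC$, and $a_1,\ldots,a_k\in K$, not all zero, such that
\begin{equation}\label{rel}
\sum_{i=1}^k a_i\,\gamma^*(b_i)\,=\,0\qquad\text{for all }\gamma\in\Gamma .
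\end{equation}
Choose such a relation with $k$ minimal, and normalize it so that $a_1=1$. For
$\sigma\in\Gamma$, applying $\sigma^*$ shows that \eqref{rel} also holds with
the coefficients $\sigma^*(a_i)$. The difference of the two relations is
shorter, so $\sigma^*(a_i)=a_i$ for all $i$. Hence all $a_i$ are constants.
Taking $\gamma=1$ in \eqref{rel} now contradicts the independence of the $b_i$.

For $m\geq1$ let $P_m$ be the affine space $(G_+\times G_-)^m$. Composing the
$2m$ translations gives a rational map
$$
\varphi_m\,:\,X\times P_m\,\dashrightarrow\, X .
$$
For every $p\in P_m$, this map is defined at the generic point of
$X\times\{p\}$, where it restricts to an element $\gamma_p$ of $\Gamma$. Let
$Z_m\subset X\times X$ be the closure of the image of
$(x,p)\longmapsto(x,\varphi_m(x,p))$. It is irreducible, and it is the closure
of the union of the graphs of the $\gamma_p$. We have $Z_m\subset Z_{m+1}$, so
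this sequence of irreducible closed subsets is stationary. Every element of
$\Gamma$ equals $\gamma_p$ for some $m$ and $p$. By the previous paragraph,
$Z_m=X\times X$ for large $m$. For such an $m$ and a general point $x\in X$,
the rational map $\varphi_m(x,-):P_m\dashrightarrow X$ is dominant.
\end{proof}

\begin{proposition}\label{prop1}
Let $\Gm$ act on a smooth projective variety $X$. Assume that all but finitely
many of the $\Gm$--stable prime divisors of $X$ contain the source or the sink.
Then $X$ is unirational.
\end{proposition}

\begin{proof}
Set $K_\pm=\pi_\pm^*\,\CC(F_\pm)$. By \eqref{bb}, the field $\CC(X)$ is purely
transcendental over each of them. In view of Lemma \ref{lem1}, it suffices to
show that $K_+\cap K_-=\CC$.

Suppose that $g=\pi_+^*(g_+)=\pi_-^*(g_-)$ is not constant. As $X$ is
projective, for each $c\in\CC$ there is a prime divisor $D_c$ along which $g-c$
vanishes. These divisors are pairwise distinct. They are $\Gm$--stable, because
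$g$ is invariant and $\Gm$ is connected. On the other hand, $g_\pm-c$ is a
nonzero rational function on $F_\pm$. So its pullback $g-c$ is regular and
invertible at the generic point of $F_\pm$. Therefore no $D_c$ contains $F_+$
or $F_-$. This contradicts the hypothesis.
\end{proof}

\begin{theorem}\label{thm1}
Let $X$ be a smooth projective variety of Picard number one with a nontrivial
action of $\Gm$. Then $X$, its source and its sink are unirational.
\end{theorem}

\begin{proof}
Suppose that a $\Gm$--stable prime divisor $D$ contains neither $F_+$ nor
$F_-$. A general point $x\in X^+\cap X^-$ is not fixed, and none of the points
$x$, $\pi_+(x)$, $\pi_-(x)$ lies on $D$. Then the complete curve
$$
\overline{\Gm\cdot x}\,=\,\Gm\cdot x\,\cup\,\{\pi_+(x),\,\pi_-(x)\}
$$
is disjoint from $D$. This is impossible, since $D$ is ample. So $X$ is
unirational by Proposition \ref{prop1}. The varieties $F_\pm$ are dominated by
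open subsets of $X$, and hence they are unirational as well.
\end{proof}

\begin{corollary}\label{cor1}
Let $X$ be a Fano manifold of Picard number one. Then $X$ is unirational in each
of the following cases:
\begin{enumerate}
\item the identity component of $\Aut(X)$ is not unipotent;
\item $X$ has a K\"ahler--Einstein metric and $\Aut(X)$ is infinite;
\item $X=f^{-1}(1)$ for a smooth projective $\Gm$--equivariant morphism
$f:\mathcal X\longrightarrow\Af^1$, where $\Gm$ acts on $\Af^1$ by
multiplication, and $X_0=f^{-1}(0)$ is not isomorphic to $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\Aut(X)$ is linear algebraic, since it preserves the ample line
bundle $K_X^{-1}$. A connected linear algebraic group which is not unipotent
contains $\Gm$. So (1) follows from Theorem \ref{thm1}. In case (2) the group
$\Aut(X)$ is reductive by Matsushima's theorem \cite{Ma}, and (1) applies.

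In case (3), let $F$ be the source of $X_0$. It is a component of the fixed
locus of $\mathcal X$. Its normal weights in $\mathcal X$ are its normal weights
in $X_0$ together with one additional weight $1$. So \eqref{bb} applies to
$F\subset\mathcal X$. The function $f$ has weight one, and hence on
$F^\circ\times V$ it has the form
$$
f\,=\,\sum a_iy_i ,
$$
where the $y_i$ are the coordinates of weight one on $V$ and the $a_i$ are
functions on $F^\circ$. Since $f$ is smooth, the $a_i$ have no common zero.
Consequently $X=f^{-1}(1)$ is birational to $F\times\Af^{\dim V-1}$.

Suppose that the action on $X_0$ is trivial. Then $F=X_0$ and $\dim V=1$.
Moreover, every point of $\mathcal X$ has a limit as $t\to0$, because $f$ is
proper. So $\pi_+$ restricts to an isomorphism $X\longrightarrow X_0$, contrary
to the assumption. Thus the action on $X_0$ is nontrivial. As
$b_2(X_0)=b_2(X)=1$, Theorem \ref{thm1} shows that $F$ is unirational. Hence so
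is $X$.
\end{proof}

\begin{corollary}\label{cor2}
Let $X$ be a smooth projective variety of dimension $n$ and Picard number one,
with an effective action of a torus $T$ of rank $r\geq1$. Then $X$ is birational
to the product of a projective space and a unirational variety of dimension at
most $\max\{0,n-2r\}$. In particular, $X$ is rational if $n\leq 2r+2$.
\end{corollary}

\begin{proof}
Embed $X$ equivariantly in $\PP(W)$, where $W$ is a representation of $T$, so
that $X$ lies in no hyperplane. The convex hull $\Delta$ of the weights of $W$
has dimension $r$. Choose a one-parameter subgroup $\lambda$ of $T$ whose
minimum on $\Delta$ is attained exactly along a facet, and let $F$ be the source
for $\lambda$. For general $x\in X$, the point
$\lim_{t\to0}\lambda(t)\cdot x\in F$ has a nonzero component of every weight
lying on this facet. So its $T$--orbit has dimension $r-1$. Therefore $T$ acts
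on $F$ through an effective action of a torus of rank $r-1$.

If $F$ is a divisor, then $X\simeq\PP^n$ (see Section \ref{se2}). So assume that
$\dim F\leq n-2$. Recall that $X$ is birational to $F\times\PP^{n-\dim F}$. If
$r=1$, then $F$ is unirational by Theorem \ref{thm1}. If $r\geq2$, then $F$ has
positive dimension and Picard number one, and we conclude by induction on $r$.
The last assertion holds because unirational curves and surfaces are rational.
\end{proof}

\section{Automorphism group of the affine cone}

The translations in the proof of Lemma \ref{lem1} are only birational. We now
show that on the cone over $X$ they can be replaced by regular actions of $\Ga$.

\begin{lemma}\label{lem2}
Let $R=\bigoplus_{j\geq0}R_j$ be a finitely generated graded $\CC$--algebra
which is a domain. Assume that its localization at the prime ideal
$\mathfrak p=\bigoplus_{j>0}R_j$ is regular. Then there are finitely many
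locally nilpotent derivations of $R$ whose common kernel is $R_0$.
\end{lemma}

\begin{proof}
Let $k$ be the field of fractions of $R_0$. Then $R\otimes_{R_0}k$ is a
positively graded $k$--algebra whose local ring at the irrelevant ideal is
$R_{\mathfrak p}$. Since this local ring is regular, a minimal set of
homogeneous generators is algebraically independent. Hence
$$
R\otimes_{R_0}k\,=\,k[y_1,\ldots,y_c]
$$
is a polynomial ring. Choose $0\neq h\in R_0$ such that each derivation
$\partial_i=h\,\partial/\partial y_i$ maps a fixed finite set of generators of
$R$ into $R$. Then $\partial_i$ preserves $R$. It is locally nilpotent, since
$h\in k$. The common kernel of the $\partial_i$ in $R$ is $R\cap k=R_0$.
\end{proof}

Let $R=\bigoplus_{\chi\in\ZZ^2}R_\chi$ be a finitely generated normal graded
domain with $R_{(0,0)}=\CC$. Assume that the degrees $\chi$ with $R_\chi\neq0$
span a strictly convex cone of dimension two. Let $\rho_+$ and $\rho_-$ be its
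edges, and put
$$
A_\pm\,=\,\bigoplus_{\chi\in\rho_\pm}R_\chi ,\qquad
\mathfrak p_\pm\,=\,\bigoplus_{\chi\notin\rho_\pm}R_\chi .
$$
The point of $Y=\Spec R$ defined by the ideal $\bigoplus_{\chi\neq0}R_\chi$ is
called the \emph{vertex}.

\begin{proposition}\label{prop2}
Assume that the divisor class group of $Y$ is a torsion group, and that $R$ is
regular at $\mathfrak p_+$ and at $\mathfrak p_-$. The latter condition holds if
$Y$ is smooth away from the vertex. Then
\begin{enumerate}
\item $\SAut(Y)$ has an open orbit $O$, and $Y\setminus O$ has codimension at
least two,
\item $\SAut(Y)$ is $m$--transitive on $O$ for every $m$, and
\item $O$ is the image of a morphism from an affine space.
\end{enumerate}
\end{proposition}

\begin{proof}
Each edge contains the degree of a nonconstant homogeneous generator of $R$. So
$A_\pm\neq\CC$, and $\mathfrak p_\pm$ is not the ideal of the vertex. This
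justifies the second sentence of the statement.

Choose an integral linear form which vanishes on $\rho_+$ and is positive on
$\rho_-\setminus\{0\}$. It defines a non-negative grading of $R$, whose part of
degree zero is $A_+$ and whose part of positive degree is $\mathfrak p_+$. By
Lemma \ref{lem2}, every $\SAut(Y)$--invariant element of $R$ lies in $A_+$. In
the same way it lies in $A_-$. Hence
\begin{equation}\label{inv}
R^{\SAut(Y)}\,=\,A_+\cap A_-\,=\,\CC .
\end{equation}
Note also that the units of $R$ are constants, since $R$ has a non-negative
grading whose part of degree zero is $\CC$.

We claim that no prime divisor $D\subset Y$ is stable under $\SAut(Y)$. Indeed,
a positive multiple of $D$ is the divisor of a function $p\in R$. If $D$ is
stable, then every $\Ga$--subgroup of $\Aut(Y)$ preserves the line $\CC p$. It
then fixes $p$, because $\Ga$ has no nontrivial characters. This contradicts
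\eqref{inv}.

Since $\SAut(Y)$ is generated by connected groups, it preserves each irreducible
component of a stable closed subset. By the claim, an invariant rational
function has neither zeros nor poles, and so it is constant. By (b) of Section
\ref{se2} there is an open orbit $O$. Again by the claim, $Y\setminus O$ has no
component of codimension one. This proves (1). As the cone of degrees has
dimension two, we have $\dim Y\geq2$. So (2) and (3) follow from (c) and (a) of
Section \ref{se2}.
\end{proof}

\begin{theorem}\label{thm2}
Let $X$ be a smooth projective variety of dimension $n$ and Picard number one,
with a nontrivial action of $\Gm$. Let $L$ be the ample generator of $\Pic(X)$,
and let
$$
Y\,=\,\Spec\bigoplus_{d\geq0}H^0(X,L^d) .
$$
Then the following hold.
\begin{enumerate}
\item The group $\SAut(Y)$ has an open orbit in $Y$ whose complement has
codimension at least two, and it is $m$--transitive on this orbit for every $m$.
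\item There is a morphism $\Af^N\longrightarrow X$ whose image is an open subset
with complement of codimension at least two.
\item There is a dominant morphism $\Af^n\longrightarrow X$.
\end{enumerate}
\end{theorem}

\begin{proof}
The ring $R=\CC[Y]$ is normal and finitely generated. Let $o$ be the point of
$Y$ defined by the sections of positive degree. The natural map
$q:Y\setminus\{o\}\longrightarrow X$ is the principal $\Gm$--bundle associated
to $L^{-1}$. So $Y\setminus\{o\}$ is smooth, and the class group of $Y$ is
$\Pic(X)/\ZZ L=0$.

Choose a $\Gm$--linearization of $L$, and let $R_{(d,j)}$ be the subspace of
weight $j$ in $H^0(X,L^d)$. Since $H^0(X,\mathcal O_X)=\CC$ and $R$ is finitely
generated, the degrees of this bigrading span a strictly convex cone. The action
on $X$ is nontrivial, so $H^0(X,L^d)$ has at least two weights when $L^d$ is
very ample. Hence the cone has dimension two. The vertex is $o$, and (1) follows
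from Proposition \ref{prop2}.

Let $O$ be the open orbit. As $\SAut(Y)$ is normal in $\Aut(Y)$, the set $O$ is
stable under all automorphisms of $Y$, in particular under the scalar action.
If $Y$ is singular at $o$, then $o\notin O$. In this case $O=q^{-1}(U)$ for an
open subset $U\subset X$ whose complement has codimension at least two, and
Proposition \ref{prop2}(3) gives a surjective morphism
$\Af^N\longrightarrow U$. If $Y$ is smooth at $o$, then $R$ is a polynomial ring
in homogeneous variables. They have degree one, because the scalar action on
$Y\setminus\{o\}$ is free. So $X=\PP^n$, and we apply (a) of Section \ref{se2}
to the orbit $Y\setminus\{o\}$ of ${\rm SL}(n+1,\CC)$. This proves (2).

Finally, choose a point of $\Af^N$ at which the morphism in (2) is smooth, and
an affine subspace of dimension $n$ through this point which is transversal to
the fiber. The restriction to this subspace is dominant. This proves (3).
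\end{proof}

\begin{remark}
Neither smoothness nor the condition on the Picard number can be dropped from
Theorem \ref{thm1}. Let $Z\subset\PP^4$ be a smooth hypersurface of degree six.
Then $Z\times\PP^1$ is smooth of Picard number two, and the projective cone over
$Z$ has divisor class group $\ZZ$ and one singular point. Both carry a
nontrivial action of $\Gm$, and neither is unirational.
\end{remark}

\begin{remark}
Under the hypotheses of Proposition \ref{prop2}, the variety $Y$ need not be
stably rational. Let $Z$ be a very general cubic threefold. There are vector
bundles of rank two on $Z$ and on a prime Fano threefold $Z'$ of degree $14$
whose projectivizations $P$ and $P'$ are two small resolutions of a quartic in
$\PP^5$, related by a flop \cite[Section 2]{Ku}. Let $R$ be the Cox ring of $P$,
which is also that of $P'$. It is finitely generated, since $-K_P$ is nef and
big \cite{BCHM}, and it is factorial \cite{EKW}. The rings $A_+$ and $A_-$ are
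the Cox rings of $Z$ and $Z'$. Trivializing the corresponding vector bundle on
an open subset shows that $R$ becomes a polynomial ring in two variables over
the field of fractions of $A_\pm$. So $R$ is regular at $\mathfrak p_\pm$. But
$\Spec R$ is birational to $Z\times\Af^3$, and $Z$ is not stably rational
\cite{EGS}. We do not know an irrational smooth $X$ as in Theorem \ref{thm1}.
\end{remark}

\begin{remark}
The isomorphism \eqref{bb} holds over any algebraically closed field. The proofs
of Lemma \ref{lem1}, Proposition \ref{prop1} and Theorem \ref{thm1} do not use
the characteristic. Hence these three statements are valid in positive
characteristic as well.
\end{remark}

\begin{thebibliography}{AFKKZ}

\bibitem[AFKKZ]{AFKKZ} I. Arzhantsev, H. Flenner, S. Kaliman, F. Kutzschebauch
and M. Zaidenberg, Flexible varieties and automorphism groups, \emph{Duke Math.
J.} \textbf{162} (2013), 767--823.

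\bibitem[AKZ]{AKZ} I. Arzhantsev, K. Kuyumzhiyan and M. Zaidenberg, Flag
varieties, toric varieties, and suspensions: three instances of infinite
transitivity, \emph{Sb. Math.} \textbf{203} (2012), 923--949.

\bibitem[BB]{BB} A. Bia{\l}ynicki-Birula, Some theorems on actions of algebraic
groups, \emph{Ann. of Math.} \textbf{98} (1973), 480--497.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan,
Existence of minimal models for varieties of log general type, \emph{J. Amer.
Math. Soc.} \textbf{23} (2010), 405--468.

\bibitem[BKN]{BKN} I. Biswas, S. S. Kannan and D. S. Nagaraj, On a smooth
compactification of ${\rm PSL}(n,\CC)/T$, arXiv:1501.04031.

\bibitem[BKK]{BKK} F. Bogomolov, I. Karzhemanov and K. Kuyumzhiyan,
Unirationality and existence of infinitely transitive models, in
\emph{Birational geometry, rational curves, and arithmetic}, Springer, 2013.

\bibitem[BWW]{BWW} J. Buczy\'nski and J. A. Wi\'sniewski, with an appendix by
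A. Weber, Algebraic torus actions on contact manifolds, \emph{J. Differential
Geom.} \textbf{121} (2022).

\bibitem[Ca]{Ca} F. Campana, Connexit\'e rationnelle des vari\'et\'es de Fano,
\emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{25} (1992), 539--545.

\bibitem[CPS]{CPS} I. Cheltsov, V. Przyjalkowski and C. Shramov, Fano threefolds
with infinite automorphism groups, \emph{Izv. Math.} \textbf{83} (2019),
860--907.

\bibitem[EKW]{EKW} E. J. Elizondo, K. Kurano and K. Watanabe, The total
coordinate ring of a normal projective variety, \emph{J. Algebra} \textbf{276}
(2004), 625--637.

\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman and S. Schreieder, Matroids and
the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.

\bibitem[KPZ]{KPZ} T. Kishimoto, Yu. Prokhorov and M. Zaidenberg,
$\Ga$-actions on affine cones, \emph{Transform. Groups} \textbf{18} (2013),
1137--1153.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, Rational connectedness
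and boundedness of Fano manifolds, \emph{J. Differential Geom.} \textbf{36}
(1992), 765--779.

\bibitem[Ku]{Ku} A. Kuznetsov, Derived categories of cubic and $V_{14}$
threefolds, \emph{Proc. Steklov Inst. Math.} \textbf{246} (2004), 171--194.

\bibitem[KPS]{KPS} A. Kuznetsov, Yu. Prokhorov and C. Shramov, Hilbert schemes
of lines and conics and automorphism groups of Fano threefolds, \emph{Jpn. J.
Math.} \textbf{13} (2018), 109--185.

\bibitem[Ma]{Ma} Y. Matsushima, Sur la structure du groupe d'hom\'eomorphismes
analytiques d'une certaine vari\'et\'e k\"ahl\'erienne, \emph{Nagoya Math. J.}
\textbf{11} (1957), 145--150.

\bibitem[MS]{MS} S. Mori and H. Sumihiro, On Hartshorne's conjecture, \emph{J.
Math. Kyoto Univ.} \textbf{18} (1978), 523--533.

\bibitem[ORSW]{ORSW} G. Occhetta, E. A. Romano, L. E. Sol\'a Conde and J. A.
Wi\'sniewski, Small modifications of Mori dream spaces arising from
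$\CC^*$-actions, \emph{Eur. J. Math.} \textbf{8} (2022).

\bibitem[PZ]{PZ} Yu. Prokhorov and M. Zaidenberg, Affine cones over Fano--Mukai
fourfolds of genus 10 are flexible, in \emph{The art of doing algebraic
geometry}, Birkh\"auser, 2023.

\end{thebibliography}

\end{document}
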